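\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Gb}{\overline{G}}

\title[Cohomology at Infinity and $L^2$--Homology]
{Cohomology at Infinity and the $L^2$--Homology of Poincar\'e Duality Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the first $L^2$--Betti number of a torsion--free group $G$ of type $\FP_2$ vanishes whenever $H^1(G;RG)$ and $H^2(G;RG)$ vanish for some non--zero commutative ring $R$, and we extend this to group pairs. No duality, finite presentation or bound on the dimension is required. For an aspherical $\PD^n$--pair with $n\geq 3$, we show that every subgroup of the fundamental group has vanishing $L^2$--Betti number in degree $n-1$. In dimension three it follows that the subgroups of geometric dimension two are locally indicable and almost coherent.
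\end{abstract}

\section{Introduction}
A $\PD^n$--pair is a pair $(X,\partial X)$ of CW--complexes which satisfies $n$--dimensional Lefschetz duality for all local coefficients, with $\partial X$ a $\PD^{n-1}$--complex. We use the definitions of \cite{Bleile}, so $X$ need not be finitely dominated and $\partial X$ may be empty.

In dimension three, the classification, realisation and decomposition theorems of \cite{Bleile} and the loop theorem of Crisp \cite{Crisp} direct attention to the aspherical pairs. Wall's problem \cite{Wall} is whether each of these has the homotopy type of a compact $3$--manifold. If so, the $L^2$--Betti numbers of $X$ must be those computed by Lott and L\"uck \cite{LottLuck}, and $\pi_1(X)$ must be coherent, by Scott's theorem \cite{Scott}. We do not solve Wall's problem. We establish the first of these consequences in full, and a homological form of the second for subgroups of geometric dimension two.

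The vanishing behind both results is not a feature of duality. It needs only that cohomology with coefficients in the group ring is zero in degrees one and two. Throughout, $R$ is a non--zero commutative ring and $\beta_s$ denotes the $s$--th $L^2$--Betti number \cite{Luck}.

Section 2 translates this hypothesis into statements about cochains on a Cayley complex and collects the known results we need. In Section 3 we assume $\beta_1(G)>0$ and compactify $G$ by a continuum on which it acts as a convergence group. The cut points of this continuum are studied in Section 4.

\smallskip

Section 5 derives a contradiction, and so proves our main result.
\begin{theorem}[VANISHING I]\label{van1}
Let $G$ be a torsion--free group of type $\FP_2$ over $R$. If $H^1(G;RG)=H^2(G;RG)=0$, then $\beta_1(G)=0$.
\end{theorem}
Free groups and surface groups show that neither cohomological condition can be omitted. By passing to a subgroup of finite index, it is enough that $G$ be virtually torsion--free. For such groups the theorem covers all duality groups of dimension at least three, and all finitely presented groups which are one--ended and simply connected at infinity. There is also a relative version, with cohomology of group pairs as in \cite{BieriEckmann}.
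\begin{theorem}[VANISHING II]\label{van2}
Let $G$ be a torsion--free group of type $\FP_2$ over $R$ and $\{G_i\}$ a finite family of finitely generated subgroups. If $H^s(G,\{G_i\};RG)=0$ for $s=1,2$, then $\beta_1(G,\{G_i\})=0$.
\end{theorem}

\smallskip

In Section 6 we return to Poincar\'e duality pairs. No condition is imposed on the boundary, which need not be $\pi_1$--injective.
\begin{theorem}[DUALITY]\label{dual}
Let $(X,\partial X)$ be a $\PD^n$--pair with $X$ aspherical and $n\geq3$. Then $\beta_{n-1}(H)=0$ for every subgroup $H$ of $\pi_1(X)$. If $n=3$ and $\pi_1(X)\neq1$, then $\beta_1(X)=-\chi(X)$ and $\beta_s(X)=0$ for $s\neq1$.
\end{theorem}
Taking $\partial X=\emptyset$ and $H=\pi_1(X)$ gives the Singer conjecture in degrees $1$ and $n-1$. The statement for arbitrary subgroups leads to the following result. A group is \emph{almost coherent} if its finitely generated subgroups are of type $\FP_2$.
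\begin{theorem}[SUBGROUPS]\label{sub}
Let $(X,\partial X)$ be a $\PD^3$--pair with $X$ aspherical, and let $H\leq\pi_1(X)$ have a $2$--dimensional Eilenberg--Mac\,Lane complex. Then $H$ is locally indicable and almost coherent. If $\partial X=\emptyset$ and $H$ is finitely generated with one end, then $H$ contains a closed surface group.
\end{theorem}
This answers Hillman's Questions 11 and 14 in \cite{Hillman} for subgroups of geometric dimension two.

The closest earlier result is the proof by OpenAI \cite{OpenAI1} of the Singer conjecture for finite aspherical $\PD^4$--complexes, and we follow its overall strategy. There, too, a function of finite energy with connected level sets yields a boundary with a convergence action, and the vanishing of $H^2$ makes this boundary resemble a tree. Section 3 is a version of that construction, and the majority vote among three boundary points in Section 5 also appears in \cite{OpenAI1}. That paper then applies Bowditch's theory of cut points and proves local connectivity by the method of Bestvina and Mess \cite{BestvinaMess}. We replace the first step by a direct construction of an $\mathbb R$--tree, in the spirit of \cite{Bowditch1,Levitt,Swarup}, which needs no finite presentation. We replace the second by Lemma \ref{extreme}, which produces a cut point without proving local connectivity. The proof of Theorem \ref{sub} uses Howie's towers of cyclic covers \cite{Howie} and an argument of Adams \cite{Adams}. Wise \cite{Wise} obtained local indicability from an Euler characteristic inequality in a similar way.

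\section{Cuts, Splittings and Convergence Actions}
Until Theorem \ref{van1} is proved, $G$ is a non--trivial group satisfying its hypotheses. Take a finite symmetric generating set $S$ with $1\notin S$. Let $Y$ be the simplicial $2$--complex obtained from the Cayley graph, with edges $\{g,gs\}$, by filling in all triangles. Then $G$ acts freely on the simplices of $Y$ from the left.

Finitely many orbits of loops generate the first homology of the Cayley graph over $R$. Replacing $S$ by a large ball, we may therefore assume $H_1(Y;R)=0$. The chains of $Y$ then begin a free resolution of $R$, and homomorphisms from them to $RG$ correspond to finitely supported cochains. A subset of $G$ is \emph{connected} if it spans a connected subgraph.

\begin{lemma}\label{cochains}
For cochains on $Y$ with values in $R$ the following hold.
\begin{itemize}
\item[(i)] Every $1$--cocycle is a coboundary.
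\item[(ii)] If $u:G\to R$ and $\delta u$ has finite support, then $u$ is constant off a finite set.
\item[(iii)] If $a$ is a $1$--cochain and $\delta a$ has finite support, then $a-\delta u$ has finite support for some $u:G\to R$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from $H_1(Y;R)=0$, and (ii) from $H^1(G;RG)=0$. In (iii), $\delta a$ vanishes on all $2$--cycles, so it represents a class in $H^2(G;RG)=0$. Thus $\delta a=\delta b$ with $b$ finitely supported, and (i) applies to $a-b$.
\end{proof}

\begin{lemma}\label{nosplit}
If $G$ acts minimally and without inversions on a simplicial tree, then no edge stabiliser is trivial or infinite cyclic.
\end{lemma}
\begin{proof}
Suppose the edge $e$ has stabiliser $\langle c\rangle$. Fix a vertex $v$, and let $u$ be the indicator function of the set of $g$ for which $gv$ lies on a given side of $e$. Both sides contain points $gv$ arbitrarily far from $e$. Hence $u$ is not constant off any finite union of cosets $\langle c\rangle g$.

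If $u(g)\neq u(gs)$, then $g^{-1}e$ lies in $[v,sv]$. So $\delta u$ is supported on finitely many $\langle c\rangle$--orbits of edges. For $c=1$ this contradicts Lemma \ref{cochains}(ii).

Otherwise $\delta u=\sum_{m\in\Z}c^ma$ with $a$ finitely supported. Put $a^+=\sum_{m\geq0}c^ma$. The cochain $\delta a^+=-\sum_{m<0}c^m\delta a$ has finite support, so $a^+=\delta w+b$ with $b$ finitely supported. Then
\[ a=a^+-ca^+=\delta(w-cw)+b-cb,\]
and $w-cw$ differs by a constant from a finitely supported function $z$. Summing over translates gives $\delta u=\delta\sum_m c^mz$. Thus $u$ is constant off finitely many cosets, a contradiction.
\end{proof}

We shall use the following facts about a torsion--free convergence group acting on a continuum $M$; see \cite{Bowditch2,Tukia1,Tukia2}. We write $\Lambda(A)$ for the limit set of a subgroup $A$, which is \emph{elementary} if $\Lambda(A)$ has at most two points.
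\begin{itemize}
\item[(C1)] A non--trivial element is either loxodromic, with two fixed points, or parabolic, with one. A subgroup which fixes a point and contains a loxodromic element is cyclic. An elementary subgroup containing a parabolic element has a single limit point.
\item[(C2)] If $A$ is non--elementary, then $\Lambda(A)$ is infinite and lies in the closure of every $A$--orbit. Moreover, $A$ contains a free group of rank two, and the pairs of fixed points of its loxodromic elements are dense in $\Lambda(A)\times\Lambda(A)$.
\item[(C3)] The fixed point $\zeta$ of a parabolic element is not conical. That is, no sequence $g_n$ satisfies $g_n\zeta\to\alpha$ and $g_nx\to\beta\neq\alpha$ for all $x\neq\zeta$.
\end{itemize}

A point $\zeta\in M$ \emph{separates} $x$ from $y$ if $M\setminus\{\zeta\}$ is the disjoint union of open sets $U\ni x$ and $V\ni y$. In that case $U\cup\{\zeta\}$ and $V\cup\{\zeta\}$ are continua. Write $(x,y)$ for the set of such $\zeta$ and put $[x,y]=(x,y)\cup\{x,y\}$. This makes $M$ a pretree \cite{Bowditch1}, so that the following hold.
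\begin{itemize}
\item[(P1)] The set $[x,y]$ is linearly ordered from $x$ to $y$, and $[z,z']$ is the order interval for all $z,z'\in[x,y]$. If $y\in(x,z)$ and $z\in(y,w)$, then $x<y<z<w$ in $[x,w]$.
\item[(P2)] For every $z$, the set $[x,y]$ is the union of its initial part $[x,y]\cap[x,z]$ and its final part $[x,y]\cap[z,y]$. These have at most one point in common.
\end{itemize}

Finally, we need a consequence of the theory of Rips and Sela.
\begin{theorem}[{\cite[Corollary 5.2]{Guirardel}}]\label{rips}
Suppose a finitely generated group acts minimally and non--trivially by isometries on an $\mathbb R$--tree, with trivial arc stabilisers. Then either the tree is a line or the group splits over a cyclic, possibly trivial, subgroup.
\end{theorem}

\section{The Boundary Defined by a Function of Finite Energy}
\begin{definition}
A \emph{separating function} is a function $f:G\to\mathbb R$ with $\delta f$ square summable, such that $f\leq0$ on some infinite connected set and $f\geq1$ on another.
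\end{definition}
We assume that a separating function $f$ exists, and reach a contradiction in Theorem \ref{nosep}.

Let $\rho_0$ be the sum of $|\delta f|$ and the indicator function of the edges at $1$. Put
\[ \rho=\sum_{g\in G}\lambda^{|g|}g\rho_0,\qquad \lambda=\frac1{2|S|},\]
where $|g|$ is word length. Then $\rho$ is a positive square summable function on edges, and $g\rho\leq\lambda^{-|g|}\rho$. Let $d_\rho$ be the path metric on $G$ with edge lengths $\rho$.

A function $\varphi:G\to[0,1]$ is \emph{monotone} if it takes the values $0$ and $1$, and the sets $\{\varphi<t\}$ and $\{\varphi>t\}$ are connected for $0<t<1$. Let $W_k$ be the ball of radius $k$ about $1$ in the word metric. Let $\cM_k$ be the set of monotone functions which satisfy $|\delta\varphi|\leq k\rho$ and take both values $0$ and $1$ on $W_k$. Each $g\cM_k$ lies in some $\cM_{k'}$. The union $\cM=\bigcup_k\cM_k$ is invariant under $G$ and under $\varphi\mapsto1-\varphi$.

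\begin{lemma}\label{monotone}
If $E_0$ and $E_1$ are connected and $r=d_\rho(E_0,E_1)>0$, then some $\varphi\in\cM$ is $0$ on $E_0$ and $1$ on $E_1$.
\end{lemma}
\begin{proof}
For $0<t\leq1$ the set $\{x:d_\rho(x,E_0)<rt\}$ is connected. Let $C_t$ be the component of its complement which contains $E_1$. The sets $C_t$ decrease, and they and their complements are connected. Put $\varphi(x)=\sup\{t:x\in C_t\}$, with $\sup\emptyset=0$. Then $\{\varphi>t\}$ and $\{\varphi<t\}$ are nested unions of connected sets.

If $x$ and $y$ are adjacent and $\varphi(y)<t<\varphi(x)$, then $d_\rho(y,E_0)<rt\leq d_\rho(x,E_0)$. Hence $|\delta\varphi|\leq\rho/r$.
\end{proof}

Take $\varphi\in\cM$ and $t\in(0,1)\setminus\varphi(G)$. The \emph{level set} $L_t(\varphi)$ consists of the edges joining $\{\varphi<t\}$ to $\{\varphi>t\}$. For every non--negative function $w$ on edges,
\begin{equation}\label{coarea}
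\int_0^1\sum_{e\in L_t(\varphi)}w(e)\,dt=\sum_e w(e)|\delta\varphi(e)|.
\end{equation}
In particular, almost every level set has finite $\rho$--length.

Call two edges \emph{neighbours} if they lie in a common triangle. Any two edges of $L_t(\varphi)$ are joined by a chain of neighbours in $L_t(\varphi)$. To see this, restrict $\delta 1_{\{\varphi>t\}}$ to one class of the equivalence relation generated. The result is a cocycle, and so a coboundary $\delta u$. As $u$ is constant on both $\{\varphi<t\}$ and $\{\varphi>t\}$, the class is all of $L_t(\varphi)$. In particular, $L_t(\varphi)$ is a connected graph.

\begin{lemma}\label{estimate}
Take $\varphi\in\cM_k$, a finite set $K\supseteq W_k$, and a non--negative function $w$ on edges. Suppose that on the connected set $E$ the function $\varphi$ takes a value $\leq s$ and a value $\geq s+\varepsilon$, where $\varepsilon>0$. Then there is a path from some $y\in E$ with $\varphi(y)<s+\varepsilon$ to some $z\in K$ whose $w$--length is at most
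\[ \varepsilon^{-1}\sum_{e\not\subseteq K}w(e)|\delta\varphi(e)|.\]
\end{lemma}
\begin{proof}
By (\ref{coarea}) there is $t\in(s,s+\varepsilon)$ for which the edges of $L_t(\varphi)$ not contained in $K$ have at most this total $w$--length. The graph $L_t(\varphi)$ has an edge in $E$ and an edge in $W_k$. Start at the lower end $y$ of the former and follow an embedded path in $L_t(\varphi)$ until it first meets $K$.
\end{proof}

\begin{lemma}\label{compact}
Each $\cM_k$ is totally bounded in the supremum norm.
\end{lemma}
\begin{proof}
Given $\varepsilon>0$, choose a finite set $K\supseteq W_k$ with $k^2\sum_{e\not\subseteq K}\rho(e)^2\leq\varepsilon^2$. It suffices to show that if $\varphi,\psi\in\cM_k$ differ by at most $\varepsilon$ on $K$, then they differ by at most $5\varepsilon$ everywhere.

Suppose $\psi(x)>\varphi(x)+5\varepsilon$. The connected set $E=\{\psi>\psi(x)-\varepsilon\}$ contains $x$ and a point of $W_k$ at which $\varphi\geq1-\varepsilon$. Lemma \ref{estimate}, with $s=\varphi(x)$ and $w=k\rho$, gives $y\in E$ and $z\in K$ with $\varphi(y)<\varphi(x)+\varepsilon$ and $kd_\rho(y,z)\leq\varepsilon$. Then $\varphi(z)<\varphi(x)+2\varepsilon$ and $\psi(z)>\psi(x)-2\varepsilon$. Thus $\psi(z)-\varphi(z)>\varepsilon$, a contradiction.
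\end{proof}

Define
\[ d(x,y)=\sum_{k\geq1}2^{-k}\sup_{\varphi\in\cM_k}|\varphi(x)-\varphi(y)|,\]
so that $d\leq2d_\rho$. Lemma \ref{monotone} separates a vertex from each of the finitely many components of its complement. Hence $d$ is a metric in which every vertex is isolated. By Lemma \ref{compact} the completion $\Gb$ is compact.

The action of $G$ and the functions in $\cM$ extend continuously to $\Gb$, and these functions separate its points. Put $M=\Gb\setminus G$, and write $B(x,r)$ for open balls in $\Gb$. Since $\rho$ is square summable,
\begin{equation}\label{shrink}
d(g,gh)\to0\quad\text{as }g\to\infty,\quad\text{for each }h\in G.
\end{equation}
By compactness, for each $r>0$ there are $\varphi_1,\dots,\varphi_m\in\cM$ and $\varepsilon>0$ such that
\begin{equation}\label{detect}
d(x,y)\geq r\quad\text{implies}\quad\max_i|\varphi_i(x)-\varphi_i(y)|>\varepsilon.
\end{equation}

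\begin{proposition}\label{boundary}
\hfill
\begin{itemize}
\item[(i)] The space $M$ is a continuum with more than one point.
\item[(ii)] For each $\xi\in M$ and each neighbourhood $U$ of $\xi$ in $\Gb$, there is a neighbourhood $V$ of $\xi$ such that $V\cap G$ lies in one component of $U\cap G$.
\item[(iii)] For each $\varepsilon>0$ there is a finite set $K(\varepsilon)\subseteq G$ such that
\[ g\big(\Gb\setminus B(g^{-1},\varepsilon)\big)\subseteq B(g,\varepsilon)\quad\text{for all }g\notin K(\varepsilon).\]
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma \ref{monotone}, connected sets at positive $d_\rho$--distance have disjoint closures.

(i) This remark applies to the two infinite sets in the definition of $f$, so $M$ has more than one point. If $M$ were disconnected, (\ref{shrink}) would give an infinite subset of $G$ with infinite complement and finite coboundary. This is excluded by Lemma \ref{cochains}(ii).

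(ii) Choose $r$ such that $B(\xi,4r)\subseteq U$ and $1\notin B(\xi,4r)$. By (\ref{coarea}) and (\ref{detect}) there are finitely many level sets, each of finite $\rho$--length, such that every path between vertices at distance at least $r/2$ contains an edge of one of them. Deleting finitely many edges from a connected graph leaves finitely many components. Hence the vertices of these level sets are covered by a finite collection of connected sets of diameter less than $r$. Add to the collection, as one--point sets, the ends of the finitely many edges of $d$--length at least $r/2$.

Given a vertex $x\in B(\xi,r)$, follow a path from $x$ to $1$, and stop just before it first leaves $B(\xi,2r)$. The last vertex is an end of one of these long edges, or it is at distance at least $r/2$ from $x$. So $x$ is joined within $B(\xi,2r)$ to a member of the collection, and that member lies in $B(\xi,3r)$. Thus only finitely many components of $G\cap B(\xi,3r)$ meet $B(\xi,r)$.

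If two of these lie in different components of $U\cap G$, then their $d_\rho$--distance is at least $r/2$, and their closures are disjoint. So those with $\xi$ in their closure lie in one component of $U\cap G$. Choose $V\subseteq B(\xi,r)$ missing the others.

(iii) Otherwise there are distinct $g_n\in G$ and points $x_n\in\Gb$ with $d(x_n,g_n^{-1})\geq\varepsilon$ and $d(g_nx_n,g_n)\geq\varepsilon$. We may assume $g_n^{-1}\to\xi$ and $x_n\to\zeta\neq\xi$. Choose $\psi\in\cM$ and numbers $c,c'$ with $\psi(\zeta)<c<c'<\psi(\xi)$. The connected set $E=\{\psi<c\}$ has $x_n$ in its closure for large $n$. By (\ref{shrink}), the diameter of $g_nE$ is then eventually at least $\varepsilon/2$.

By (\ref{detect}), after passing to a subsequence, some fixed $\varphi\in\cM_k$ varies by more than a fixed $\varepsilon'>0$ on each $g_nE$. Apply Lemma \ref{estimate} with $K=W_k$ and $w=g_n|\delta\psi|$. We obtain $y_n\in g_nE$ and $z_n\in W_k$ with
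\[ |\psi(g_n^{-1}y_n)-\psi(g_n^{-1}z_n)|\leq\frac1{\varepsilon'}\big\langle g_n|\delta\psi|,|\delta\varphi|\big\rangle.\]
The right side tends to $0$, as both functions are square summable and $g_n\to\infty$. But $\psi(g_n^{-1}y_n)<c$, while $\psi(g_n^{-1}z_n)\to\psi(\xi)>c'$.
\end{proof}

By (iii), $G$ acts on $M$ as a convergence group, and $\Lambda(A)$ is the set of accumulation points of $A$ in $\Gb$. In particular, $\Lambda(G)=M$ and $G$ is non--elementary.

For a function $u$ on $G$, let $\Sigma(u)\subseteq M$ be the set of accumulation points of the edges on which $u$ is not constant. By (ii), $u$ extends to a locally constant function on $\Gb\setminus\Sigma(u)$. We now use the vanishing of $H^2$ to find a point which almost separates $M$.

\begin{proposition}\label{weakcut}
For distinct $p,q\in M$ there is a point $\xi\in M\setminus\{p,q\}$ with the following property. For every sufficiently small $r>0$ there is $u:G\to\{0,1\}$ with $\Sigma(u)\subseteq B(\xi,r)$ and $u(p)\neq u(q)$.
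\end{proposition}
\begin{proof}
Choose $\varphi\in\cM$ and $t$ such that $\varphi(p)<t<\varphi(q)$ and $L=L_t(\varphi)$ has finite $\rho$--length. Put $u_0=1_{\{\varphi>t\}}$.

Given $\varepsilon>0$, remove finitely many edges from $L$ so that the remainder has $\rho$--length less than $\varepsilon$. Under chains of neighbours, the remainder falls into finitely many classes $P_1,\dots,P_m$, each of diameter at most $2\varepsilon$. Let $a_i$ be the restriction of $\delta u_0$ to $P_i$. Then $\delta a_i$ is supported on triangles containing a removed edge.

By Lemma \ref{cochains}(iii) there are functions $u_i:G\to R$ with $a_i-\delta u_i$ finitely supported. The set $\Sigma(u_i)$ lies in $\{\varphi=t\}$ and has diameter at most $2\varepsilon$. By Lemma \ref{cochains}(ii), $u_0-\sum_i u_i$ is constant off a finite set. Hence $\sum_i(u_i(q)-u_i(p))=1$, and $u_i(p)\neq u_i(q)$ for some $i$. For this $i$ the set $\Sigma(u_i)$ is non--empty, because $M$ is connected.

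Let $u$ be the indicator function of $\{u_i=u_i(p)\}$. Take for $\xi$ an accumulation point of the sets $\Sigma(u_i)$ as $\varepsilon\to0$. It satisfies $\varphi(\xi)=t$.
\end{proof}

\section{The Tree of Cut Points}
Let $\cC$ be the set of cut points of $M$. A \emph{segment} is a set $[x,y]$ with $x,y\in\cC$ distinct. It is \emph{long} if it has at least four points. For a segment $[x,y]$, choose a non--empty open and closed subset $U_x$ of $M\setminus\{x\}$ which misses $y$, and choose $U_y$ likewise. Then $x'<x<y<y'$ in $[x',y']$ for all $x'\in U_x$ and $y'\in U_y$.

\begin{lemma}\label{proper}
If $I$ is a long segment and $J$ is a segment, then $gI\subseteq J$ for only finitely many $g\in G$.
\end{lemma}
\begin{proof}
Write $I=[a,b]$ and take $z<z'$ in $(a,b)$. Let $U$ be the side containing $a$ in a separation of $a$ from $b$ by $z$. Let $V$ be the side containing $b$ in a separation of $a$ from $b$ by $z'$. Then $A^-=U\cup\{z\}$ and $A^+=V\cup\{z'\}$ are disjoint continua.

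Write $J=[x,y]$ and fix $x'\in U_x$ and $y'\in U_y$. If $gI\subseteq J$, then (P1) shows that $g^{-1}$ maps one of the sets $\{x,x'\}$ and $\{y,y'\}$ into $A^-$ and the other into $A^+$. If there were infinitely many such $g$, then along a sequence of them the images under $g^{-1}$ of all points but at most one would have a common limit. This limit would lie in $A^-\cap A^+$.
\end{proof}

\begin{proposition}\label{discrete}
Every segment is finite.
\end{proposition}
\begin{proof}
Suppose the segment $J_0$ is infinite. We construct an action on an $\mathbb R$--tree which contradicts Theorem \ref{rips} and Lemma \ref{nosplit}.

For each $k$, choose $k$ disjoint long segments in $J_0$ and let $\mathcal S_k$ be the set of their translates. For a convex subset $I$ of a segment, let $N_k(I)$ be the largest number of disjoint members of $\mathcal S_k$ contained in $I$. This is finite by Lemma \ref{proper}. It is invariant under $G$, and it is additive up to an error of $1$ when $I$ is cut into an initial and a final part.

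Write $N_k(x,y)=N_k([x,y])$. By (P2), $N_k$ satisfies the triangle inequality up to an error of $3$, and
\begin{equation}\label{gromov}
\big|N_k(x,y)+N_k(x,z)-N_k(y,z)-2N_k([x,y]\cap[x,z])\big|\leq3.
\end{equation}
Fix $x_0\in\cC$ and put $Z_k=3+\max_{s\in S}N_k(x_0,sx_0)$. The orbit of $x_0$ is dense, so it meets $U_x$ and $U_y$ for every segment $[x,y]$. Hence every segment lies in one of the form $[gx_0,g'x_0]$, and $N_k(x,y)/Z_k$ is bounded for all $x,y\in\cC$. As $N_k(J_0)\geq k$, we have $Z_k\to\infty$.

Take a non--principal ultrafilter $\omega$. Then $D=\lim_\omega N_k/Z_k$ is an invariant pseudo--metric on $\cC$. By (\ref{gromov}) its Gromov products are
\[ (y|z)_x=\lim\nolimits_\omega N_k([x,y]\cap[x,z])/Z_k.\]
The sets $[x,y]\cap[x,z]$ and $[x,z]\cap[x,w]$ are initial parts of $[x,z]$, so one of them lies in $[x,y]\cap[x,w]$. Thus $D$ is $0$--hyperbolic. It follows \cite{Chiswell} that there is an equivariant, distance preserving map $x\mapsto\bar x$ from $\cC$ to an $\mathbb R$--tree which is the union of the arcs $[\bar x,\bar y]$.

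\smallskip
\emph{The action is non--trivial.} There is a segment $[x,y]=[x_0,sx_0]$ with $D(x,y)=1$. By (C2) there is a loxodromic element $g$ with repelling point in $U_x$ and attracting point in $U_y$. After replacing $g$ by a power, we have $g^{-1}y\in U_x$ and $gx\in U_y$. By (P1), the points $x,y,gx,gy,\dots,g^mx$ lie in this order in a segment. Hence $D(x,g^mx)\geq m$.

\smallskip
\emph{Arc stabilisers are trivial.} Suppose $g\neq1$ fixes a non--degenerate arc $\alpha$. We may assume that $\alpha$ lies in $[\bar x,\bar y]$, where it occupies the distances $t_0\leq t\leq t_1$ from $\bar x$. Put $J=[x,y]$. We claim that, for every $m$, the set
\[ J_m=J\cap g^{-1}J\cap\dots\cap g^{-m}J\]
has at least three points.

Given $t\in(t_0,t_1)$, choose $z_k\in J$ with $N_k(x,z_k)=\lfloor tZ_k\rfloor$. For $\omega$--almost all $k$ this is possible: take the upper end of the appropriate member of a largest disjoint family in $J$. Let $[x',y']$ be one of the segments $g^{-i}J$. Since $\alpha\subseteq[\bar x',\bar y']$, we may label its ends so that $(y|x')_x\leq t_0$ and $(y|y')_x\geq t_1$. For $\omega$--almost all $k$, the point $z_k$ then lies in $[x,y']$ but not in $[x,x']$. By (P2) it lies in $[x',y']$. Using three values of $t$ proves the claim.

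The element $g$ maps the convex set $O=J\cap g^{-1}J$ monotonically into $J$. Replacing $g$ by $g^2$, we may assume that it preserves the order. It moves some point $z\in O$, and we may assume $gz>z$. Let $w_0<\dots<w_l$ be the maximal string of consecutive points of the $\langle g\rangle$--orbit of $z$ which contains $z$ and lies in $J$. It is finite by Lemma \ref{proper}.

The convex set $O$ contains $w_0,\dots,w_{l-1}$ but not $w_l$, so it lies below $w_l$. Similarly, $gO$ lies above $w_0$. If $w\in J_{l+2}$, then $gw>w_0$, and inductively $g^{l+1}w>w_l$. But $g^{l+1}w\in O$. So $J_{l+2}$ is empty, contrary to the claim.

\smallskip
Now apply Theorem \ref{rips} to the minimal subtree. If this were a line, then $G$ would embed in the isometry group of $\mathbb R$, contrary to (C2). So $G$ splits over a cyclic subgroup, contrary to Lemma \ref{nosplit}.
\end{proof}

\begin{proposition}\label{tree}
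The group $G$ acts on a simplicial tree $T$, possibly a point, in which the stabiliser of each edge contains a parabolic element and fixes its fixed point. Some vertex $v$ has a finitely generated non--elementary stabiliser $A$ such that no point of $M$ separates two points of $\Lambda(A)$.
\end{proposition}
\begin{proof}
If $\cC$ is empty, let $T$ be a point. Otherwise form a graph on $\cC$ by joining $x$ to $y$ when $(x,y)=\emptyset$. It is connected, by Proposition \ref{discrete}.

Any two vertices $x,y$ on an embedded circuit are joined. Indeed, one of the two arcs from $x$ to $y$ would avoid a given point of $(x,y)$, and by (P2) that point would separate two consecutive vertices. Hence the blocks of the graph, that is, its bridges and its maximal $2$--connected subgraphs, are complete. Let $T_0$ be the bipartite tree recording the incidence of vertices and blocks. Each of its edge stabilisers fixes a point of $M$.

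We resolve $T_0$ as in \cite{Dunwoody}. Map $Y$ equivariantly to $T_0$, linearly on edges, so that the preimages of the midpoints of edges of $T_0$ are tracks. Each track is two--sided, and so separates $Y$ by Lemma \ref{cochains}(i). The graph dual to the tracks is therefore a tree. Its edge and vertex stabilisers fix edges and vertices of $T_0$ respectively. They are finitely generated, as they act cocompactly on connected complexes. Let $T$ be a minimal invariant subtree.

By Lemma \ref{nosplit} and (C1), the edge stabilisers of $T$ are non--trivial and contain no loxodromic elements. If all vertex stabilisers were elementary, each would have a single limit point. Adjacent ones would have the same limit point, and $G$ would fix it. So some vertex stabiliser $A$ is non--elementary.

As $A$ fixes no point of $M$, it preserves a block, whose closure contains $\Lambda(A)$ by (C2). A point separating two points of $\Lambda(A)$ would then separate two points of the block, which is impossible.
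\end{proof}

\section{Extreme Points and the Vanishing Theorems}
The point $\xi$ of Proposition \ref{weakcut} need not be a cut point, since we have no control over the functions $u$ as $r\to0$. The next lemma supplies this control after translation. Its essential feature is that the sets $K_j$ do not depend on $k$, $\xi$ or $Z$.

\begin{lemma}\label{extreme}
There are finite subsets $K_1,K_2,\dots$ of $G$ with the following property. For each $k\geq1$ and $r>0$ there is $r'\in(0,r)$ such that, whenever $\xi\in M$ and $Z\subseteq G$ contains a point outside $B(\xi,r)$ but accumulates only in $B(\xi,r')$, there is $h\in Z$ with
\[ h^{-1}Z\subseteq K_j\cup B(h^{-1}\xi,1/j)\quad\text{for }j=1,\dots,k,\]
and $h^{-1}B(\xi,r')\subseteq B(h^{-1}\xi,1/k)$.
\end{lemma}
\begin{proof}
We may take all radii to be at most $d(1,M)$. Let $F(r)$ be the finite set of those $g$ for which $g$ or $g^{-1}$ lies in $K(r/4)$, or $d(g,M)\geq r/4$. We first record three statements, which hold for all $\xi\in M$, $z\in\Gb$ and $g\in G$ with $d(g,\xi)\geq r$.
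\begin{itemize}
\item[(a)] If $g\notin F(r)$ and $d(z,g^{-1}\xi)\geq r/2$, then $d(gz,\xi)\geq r/2$ and $gz\neq1$.
\item[(b)] There is $r^*\in(0,r)$, depending only on $r$, such that $d(z,g^{-1}\xi)\geq r$ implies $d(gz,\xi)\geq r^*$.
\item[(c)] For each finite $F\subseteq G$ there is a finite $F'$, depending only on $r$ and $F$, such that $x\in G\setminus F'$ and $d(x,g^{-1}\xi)\geq r$ imply $gx\notin F$.
\end{itemize}
For $g\notin F(r)$, Proposition \ref{boundary}(iii) gives $d(g^{-1}\xi,g^{-1})<r/4$. In the situation of (a), it then gives $d(gz,g)<r/4$, which proves (a). Statement (b) follows from (a) and the uniform continuity of $g^{-1}$ for the finitely many $g\in F(r)$. For (c), suppose $gx\in F$ with $x$ outside a large finite set. Then $g\notin F(r)$, and $g^{-1}=x(gx)^{-1}$ is within $r/4$ of $x$ by (\ref{shrink}). Hence $d(x,g^{-1}\xi)<r$.

Given $\xi$, a \emph{step of type $j$} leads from $h$ to $hx$, where $x\in G\setminus K_j$ and $d(x,h^{-1}\xi)\geq1/j$. We choose $K_k$ and $r_k>0$ inductively, so that for all $\xi\in M$:
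\begin{itemize}
\item[$(*_k)$] if $g$ is reached from $1$ by a non--empty sequence of steps of types at most $k$, then $d(g,\xi)\geq r_k$ and $g\neq1$.
\end{itemize}
Begin with $r_0=d(1,M)$. For the inductive step put $r=\min(r_{k-1},1/k)$ and $r_k=r^*/2$. Let $K_k$ be the set $F'$ which (c) provides for $r$ and $F=F(r^*)$.

Cut a sequence of steps after each step of type $k$. This writes $g=g_1\cdots g_mw$ with $g_i=w_ix_i$, where $x_i$ is a step of type $k$, and $w_i$ and $w$ are possibly empty products of steps of smaller type. If $m=0$, use $(*_{k-1})$. Otherwise put $\xi_i=(g_1\cdots g_{i-1})^{-1}\xi$. By $(*_{k-1})$ we have $d(w_i,\xi_i)\geq r$ and $d(w,\xi_{m+1})\geq r$. By (b) and (c), $d(g_i,\xi_i)\geq r^*$ and $g_i\notin F(r^*)$. Applying (a) with radius $r^*$ to $g_m,\dots,g_1$ in turn proves $(*_k)$.

Now let $k$ and $r$ be as in the statement. Put $r''=\min(r,r_k)^*$ and $r'=\min(r'',1/k)^*$. Start at a point of $Z$ outside $B(\xi,r)$, and take steps of types at most $k$ within $Z$ for as long as possible. By $(*_k)$ and (b), the points visited are distinct and lie outside $B(\xi,r'')$. Since $Z$ accumulates only in $B(\xi,r')$, the process stops at some $h\in Z$. The first conclusion says precisely that no further step is possible. The second follows from (b).
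\end{proof}

\begin{theorem}\label{nosep}
There is no separating function on $G$.
\end{theorem}
\begin{proof}
Suppose there is one, and take $T$, $v$ and $A$ as in Proposition \ref{tree}. We shall find a point of $M$ which separates two points of $\Lambda(A)$.

Define an $A$--equivariant map $\pi:G\to A\cup\Lambda(A)$ as follows. On $A$ it is the identity. For $g\notin A$, let $\pi(g)$ be the point fixed by the stabiliser of the first edge of $[v,gv]$. If $\pi(g)\neq\pi(gs)$, then $g^{-1}v\in[v,sv]$. So the edges of $Y$ on which $\pi$ is not constant form finitely many $A$--orbits. Choose representatives, and let $Q$ be the finite set of values of $\pi$ at their ends.

Choose a finite symmetric generating set $S_A$ of $A$ which contains $Q\cap A$, a loxodromic element $c$, and a parabolic element $c_\zeta$ fixing $\zeta$ for each $\zeta\in Q\setminus A$. Let $p$ and $q$ be the fixed points of $c$, and take $\xi$ from Proposition \ref{weakcut}. Choose $r>0$ such that $B(\xi,r)$ misses the closure of $\langle c\rangle$. Finally, fix three distinct points $p_1,p_2,p_3\in\Lambda(A)$.

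\smallskip
\emph{Step 1: majority functions.} For each $k$, take $r'$ from Lemma \ref{extreme}. Proposition \ref{weakcut} gives a function $u_k:M\to\{0,1\}$ which is locally constant at every point outside $B(\xi,r')$, with $u_k(p)\neq u_k(q)$. Its values on the exceptional set $\Sigma$ are chosen arbitrarily. Extend $u_k$ to $A$ by letting $u_k(a)$ be the value taken by the majority of
\[ u_k(ap_1),\quad u_k(ap_2),\quad u_k(ap_3).\]
By Proposition \ref{boundary}(iii), if $a$ is close to a point of $M$, then so are at least two of the points $ap_i$. Hence $u_k$, as a function on $A\cup M$, is locally constant at each point of $M\setminus B(\xi,r')$. It follows that
\[ Z_k=\{a\in A:u_k(a)\neq u_k(as)\text{ for some }s\in S_A\}\]
accumulates only in $B(\xi,r')$. It meets $\langle c\rangle$, because $u_k(p)\neq u_k(q)$.

Let $h_k\in Z_k$ be given by Lemma \ref{extreme}. Replace $u_k$ by $x\mapsto u_k(h_kx)$, and so $Z_k$ by $h_k^{-1}Z_k$. The majority rule still holds, and now $1\in Z_k$. Pass to a subsequence with $h_k^{-1}\xi\to\eta$. Then for every $\varepsilon>0$ there is a finite set $K\subseteq G$ such that, for all large $k$,
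\begin{equation}\label{control}
Z_k\subseteq K\cup B(\eta,\varepsilon),\quad\text{and $u_k$ is locally constant at each point of }M\setminus B(\eta,\varepsilon).
\end{equation}

\smallskip
\emph{Step 2: the parabolic points.} Fix $\zeta\in Q\setminus A$, and take $\varepsilon$ and $K$ as in (\ref{control}). We claim that there is a finite set $K'$ such that, for all large $k$,
\begin{equation}\label{cone}
u_k(a)=u_k(a\zeta)\quad\text{for all }a\in A\setminus(K'\cup B(\eta,3\varepsilon)).
\end{equation}
By (C3) and Proposition \ref{boundary}(iii), $d(b,b\zeta)\to0$ as $b\to\infty$ in $G$. So we may enlarge $K$ to contain every $b$ with $d(b,b\zeta)\geq\varepsilon$. Let $K'$ be the set of $a\in A$ for which both rays $\{ac_\zeta^m\}_{m\geq0}$ and $\{ac_\zeta^m\}_{m\leq0}$ meet $K$. This set is finite, since $c_\zeta$ has infinite order.

If $a$ is as in (\ref{cone}), then one of its rays misses $K$. Every point of that ray, including $a$, is within $\varepsilon$ of $a\zeta$. Hence the ray misses $B(\eta,\varepsilon)$, and so misses $Z_k$. Thus $u_k$ is constant along the ray. The ray converges to $a\zeta$, where $u_k$ is locally constant. This proves the claim.

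\smallskip
\emph{Step 3: the limit.} Put $w_k=u_k\circ\pi:G\to\{0,1\}$. Suppose $w_k$ is not constant on some edge. That edge is the translate of one of our representatives by an element $a\in A$ such that $u_k$ is not constant on $aQ$. So either $a\in Z_k$, or $u_k(a)\neq u_k(a\zeta)$ for some $\zeta\in Q\setminus A$. By (\ref{control}), (\ref{cone}) and (\ref{shrink}), for each $\varepsilon>0$ there is a finite set $K''$ such that, for all large $k$, every such edge lies in $K''\cup B(\eta,\varepsilon)$.

Pass to a subsequence along which $w_k$ converges pointwise to a function $w$. Then $\Sigma(w)\subseteq\{\eta\}$, so $w$ is locally constant on $M\setminus\{\eta\}$.

Take $\zeta\in\Lambda(A)\setminus\{\eta\}$. By Proposition \ref{boundary}(ii), there is a neighbourhood $V$ of $\zeta$, independent of $k$, such that $w_k$ is constant on $V\cap G$ for all large $k$. For $a\in A$ close enough to $\zeta$ we have $w_k(a)=u_k(a)=u_k(\zeta)$. Hence
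\[ w(\zeta)=u_k(\zeta)\quad\text{for all large }k.\]

Since $1\in Z_k$, there is $s\in S_A$ with $u_k(1)\neq u_k(s)$ for infinitely many $k$. At least two of the points $p_i$ have the value $u_k(1)$, and at least two of the points $sp_j$ have the value $u_k(s)$. So there are $i$ and $j$ such that $p_i\neq\eta$, $sp_j\neq\eta$ and $u_k(p_i)\neq u_k(sp_j)$ for infinitely many $k$. Then $w(p_i)\neq w(sp_j)$, and $\eta$ separates two points of $\Lambda(A)$. This contradicts Proposition \ref{tree}.
\end{proof}

\begin{proof}[Proof of Vanishing I]
If $\beta_1(G)>0$, then the Cayley graph carries a non--constant real harmonic function $f$ with $\delta f$ square summable \cite{BekkaValette}. After an affine change, $f(a)=0$ and $f(b)=1$ for some vertices $a$ and $b$. By the maximum principle, the component of $a$ in $\{f\leq0\}$ and the component of $b$ in $\{f\geq1\}$ are infinite. So $f$ is a separating function, contrary to Theorem \ref{nosep}.
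\end{proof}

\begin{proof}[Proof of Vanishing II]
Form the graph of groups with a central vertex group $G$ which is joined, for each $i$, by an edge with group $G_i$ to a vertex with group $V_i=G\times\Z^3$. Its fundamental group $\Gamma$ is torsion--free. It is of type $\FP_2$ over $R$, since the vertex groups are and the edge groups are finitely generated. By excision, the pairs $(\Gamma,\{V_i\})$ and $(G,\{G_i\})$ have the same homology and cohomology with coefficients in any $\Gamma$--module.

The functors $H^s(G,\{G_i\};-)$ commute with direct sums for $s\leq2$. Hence $H^s(\Gamma,\{V_i\};R\Gamma)=0$ for $s=1,2$. Also $H^s(V_i;R\Gamma)=0$ for $s\leq2$, because this holds for the normal subgroup $\Z^3$. Thus Theorem \ref{van1} applies to $\Gamma$. All $L^2$--Betti numbers of the $V_i$ vanish, and so
\[ \beta_1(G,\{G_i\})=\beta_1(\Gamma,\{V_i\})=\beta_1(\Gamma)=0.\qedhere\]
\end{proof}

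\section{Poincar\'e Duality Pairs and Their Subgroups}
Write $\cN H$ for the von Neumann algebra of $H$, regarded as a subspace of $\ell^2(H)$. We use the fact that a submodule of a projective $\cN H$--module is zero if its dimension is zero \cite[Theorem 6.7]{Luck}.

\begin{lemma}\label{induced}
Let $G$ satisfy the hypotheses of Theorem \ref{van1} with $R=\Z$, and let $H\leq G$ have infinite index. Then $H^1(G;\Z G\otimes_{\Z H}\cN H)=0$.
\end{lemma}
\begin{proof}
Cochains with these coefficients correspond to complex cochains on $Y$ which vanish off finitely many $H$--orbits and whose restriction to each orbit lies in $\cN H$. A $1$--cocycle is therefore of the form $\delta f$, with $f:G\to\mathbb C$ and $\delta f$ square summable.

Let $W$ be a finite union of cosets $Hg$ containing the ends of all edges in the support of $\delta f$. Enlarge $W$ so that its complement in the infinite, locally finite graph $H\backslash Y^{(1)}$ has no finite component. Then every component of $G\setminus W$ is infinite, and $f$ is constant on each. By Theorem \ref{nosep}, applied to affine functions of the real and imaginary parts of $f$, these constants agree. So we may assume that $f=0$ off $W$.

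Given $g\in W$, choose an edge path $e_1,\dots,e_m$ from $g$ to $G\setminus W$. Then $f(hg)=-\sum_i\delta f(he_i)$ for all $h\in H$. Thus the restriction of $f$ to each coset lies in $\cN H$, and our cocycle is a coboundary.
\end{proof}

\begin{proof}[Proof of Duality]
We may pass to the orientation cover, and we may assume $G=\pi_1(X)\neq1$. The chain complex of the universal cover is equivalent to a finite complex of finitely generated projective modules \cite{Wall}. So $G$ is of type $\FP$, and in particular torsion--free. Duality gives
\[ H^s(X,\partial X;\Z G)=0\quad\text{for }s\leq2,\qquad\beta_s(X,\partial X)=\beta_{n-s}(X).\]

Suppose first that $\partial X=\emptyset$. Theorem \ref{van1} gives $\beta_{n-1}(G)=\beta_1(G)=0$, and the same follows for subgroups of finite index. If $H$ has infinite index, then Shapiro's Lemma, duality and Lemma \ref{induced} give
\[ H_{n-1}(H;\cN H)\cong H^1(G;\Z G\otimes_{\Z H}\cN H)=0.\]

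Now suppose that $\partial X\neq\emptyset$. Let $G_i\leq G$ be the images of the fundamental groups of its components. The map from $(X,\partial X)$ to the Eilenberg--Mac\,Lane pair of $(G,\{G_i\})$ is an equivalence on $X$ and is $1$--connected on $\partial X$. For all coefficients, it therefore induces an isomorphism on relative $H_1$ and monomorphisms on relative $H^1$ and $H^2$. Theorem \ref{van2} gives $\beta_{n-1}(G)=\beta_1(X,\partial X)=0$.

As $G$ has cohomological dimension at most $n-1$, the module $H_{n-1}(G;\cN G)$ is a submodule of a projective module, and so is zero. For any subgroup $H$, the $G$--module $\cN H\otimes_{\Z H}\Z G$ embeds in $\cN G$. Homology in the top degree is left exact, so $H_{n-1}(H;\cN H)=0$.

Finally, let $n=3$. As $G$ is infinite, $\beta_0(X)=0$ and $\beta_3(X)=\beta_0(X,\partial X)=0$. The boundary is homotopy equivalent to a closed surface. Duality and the exact sequence of the pair show that $\chi(X)$ and $\sum_s(-1)^s\beta_s(X)$ both equal $\chi(\partial X)/2$. Hence $\beta_1(X)=-\chi(X)$.
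\end{proof}

\begin{proof}[Proof of Subgroups]
Let $K$ be a $2$--dimensional simplicial Eilenberg--Mac\,Lane complex for $H$. Call a $2$--complex $L$ with a map to $K$ \emph{injective} if $H_2(L;\cN H)=0$. By Theorem \ref{dual}, $H_2(K;\cN H)$ has dimension zero. It lies in a free module, so $K$ is injective.

Subcomplexes of injective complexes are injective, and so are infinite cyclic covers. Indeed, the chains of such a cover are Laurent polynomials in the covering translation $t$, with coefficients in the chains of the base. A non--zero $2$--cycle may be divided by the highest possible power of $t-1$. Setting $t=1$ then gives a non--zero $2$--cycle in the base.

Suppose $A\leq H$ is finitely generated and non--trivial, with finite abelianisation. Finitely many relations of $A$ suffice to make the abelianisation finite. So there is a finite connected $2$--complex $L$ with $H^1(L;\Z)=0$, and a simplicial map $L\to K$ whose image on fundamental groups is $A$. Let $L_0\subseteq K$ be the image of $L$. If $H^1(L_i;\Z)\neq0$, lift $L\to L_i$ to a connected infinite cyclic cover, and let $L_{i+1}$ be the image of the lift.

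The surjection $L_{i+1}\to L_i$ is not injective on vertices, for otherwise the cover would have a section. As $L$ is finite, we reach an injective finite complex $L_m$ with $H^1(L_m;\Z)=0$. Hence $\chi(L_m)\geq1$. On the other hand, the image of $\pi_1(L_m)$ in $H$ contains the infinite group $A$, so $H_0(L_m;\cN H)$ has dimension zero. Therefore
\[ \chi(L_m)=-\dim_{\cN H}H_1(L_m;\cN H)\leq0.\]
This contradiction shows that $H$ is locally indicable.

Jaikin-Zapirain and Linton \cite[Theorem 1.2]{JaikinLinton} proved that a locally indicable group of cohomological dimension two with $\beta_2=0$ is almost coherent. Groups of smaller dimension are free, so $H$ is almost coherent. Finally, Kapovich and Kleiner \cite{KapovichKleiner} proved that a one--ended $\FP_2$ subgroup of infinite index in a $\PD^3$--group contains a closed surface group. This gives the last assertion.
\end{proof}

\begin{observation}
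Subgroups of infinite index in a $\PD^3$--group have cohomological dimension at most two. So a finitely generated subgroup which is not of type $\FP_2$ would be a counterexample to the Eilenberg--Ganea conjecture. That conjecture is false in general \cite{OpenAI2}, and the tower argument needs a genuine $2$--complex. The question remains whether Theorem \ref{sub} holds for all subgroups of infinite index.
\end{observation}

\begin{thebibliography}{99}

\bibitem{Adams}
J.F. Adams, \emph{A New Proof of a Theorem of W.H. Cockcroft}, Journal of the London Mathematical Society {\bf 30} (1955), 482--488.

\bibitem{BekkaValette}
M.E.B. Bekka and A. Valette, \emph{Group Cohomology, Harmonic Functions and the First $L^2$--Betti Number}, Potential Analysis {\bf 6} (1997), 313--326.

\bibitem{BestvinaMess}
M. Bestvina and G. Mess, \emph{The Boundary of Negatively Curved Groups}, Journal of the American Mathematical Society {\bf 4} (1991), 469--481.

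\bibitem{BieriEckmann}
R. Bieri and B. Eckmann, \emph{Relative Homology and Poincar\'e Duality for Group Pairs}, Journal of Pure and Applied Algebra {\bf 13} (1978), 277--319.

\bibitem{Bleile}
B. Bleile, \emph{Poincar\'e Duality Pairs of Dimension Three}, Forum Mathematicum {\bf 22} (2010), 277--301.

\bibitem{Bowditch1}
B.H. Bowditch, \emph{Treelike Structures Arising from Continua and Convergence Groups}, Memoirs of the American Mathematical Society {\bf 139} (1999), No. 662.

\bibitem{Bowditch2}
B.H. Bowditch, \emph{Convergence Groups and Configuration Spaces}, Geometric Group Theory Down Under, de Gruyter (1999), 23--54.

\bibitem{Chiswell}
I. Chiswell, \emph{Introduction to $\Lambda$--Trees}, World Scientific (2001).

\bibitem{Crisp}
J. Crisp, \emph{An Algebraic Loop Theorem and the Decomposition of $\PD^3$--Pairs}, Bulletin of the London Mathematical Society {\bf 39} (2007), 46--52.

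\bibitem{Dunwoody}
M.J. Dunwoody, \emph{The Accessibility of Finitely Presented Groups}, Inventiones Mathematicae {\bf 81} (1985), 449--457.

\bibitem{Guirardel}
V. Guirardel, \emph{Actions of Finitely Generated Groups on $\mathbb R$--Trees}, Annales de l'Institut Fourier {\bf 58} (2008), 159--211.

\bibitem{Hillman}
J.A. Hillman, \emph{Some Questions on Subgroups of $3$--Dimensional Poincar\'e Duality Groups}, arXiv:1608.01407.

\bibitem{Howie}
J. Howie, \emph{On Pairs of $2$--Complexes and Systems of Equations over Groups}, Journal f\"ur die reine und angewandte Mathematik {\bf 324} (1981), 165--174.

\bibitem{JaikinLinton}
A. Jaikin-Zapirain and M. Linton, \emph{On the Coherence of One--Relator Groups and Their Group Algebras}, Annals of Mathematics {\bf 201} (2025), 909--959.

\bibitem{KapovichKleiner}
M. Kapovich and B. Kleiner, \emph{Coarse Alexander Duality and Duality Groups}, Journal of Differential Geometry {\bf 69} (2005), 279--352.

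\bibitem{Levitt}
G. Levitt, \emph{Non--Nesting Actions on Real Trees}, Bulletin of the London Mathematical Society {\bf 30} (1998), 46--54.

\bibitem{LottLuck}
J. Lott and W. L\"uck, \emph{$L^2$--Topological Invariants of $3$--Manifolds}, Inventiones Mathematicae {\bf 120} (1995), 15--60.

\bibitem{Luck}
W. L\"uck, \emph{$L^2$--Invariants: Theory and Applications to Geometry and $K$--Theory}, Springer Verlag (2002).

\bibitem{OpenAI1}
OpenAI, \emph{The Singer Conjecture in Dimension Four}, Preprint (2026), github.com/openai/math.

\bibitem{OpenAI2}
OpenAI, \emph{A Finitely Generated Counterexample to the Eilenberg--Ganea Conjecture}, Preprint (2026), github.com/openai/math.

\bibitem{Scott}
G.P. Scott, \emph{Finitely Generated $3$--Manifold Groups Are Finitely Presented}, Journal of the London Mathematical Society (2) {\bf 6} (1973), 437--440.

\bibitem{Swarup}
G.A. Swarup, \emph{On the Cut Point Conjecture}, Electronic Research Announcements of the American Mathematical Society {\bf 2} (1996), 98--100.

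\bibitem{Tukia1}
P. Tukia, \emph{Convergence Groups and Gromov's Metric Hyperbolic Spaces}, New Zealand Journal of Mathematics {\bf 23} (1994), 157--187.

\bibitem{Tukia2}
P. Tukia, \emph{Conical Limit Points and Uniform Convergence Groups}, Journal f\"ur die reine und angewandte Mathematik {\bf 501} (1998), 71--98.

\bibitem{Wall}
C.T.C. Wall, \emph{Poincar\'e Duality in Dimension 3}, Geometry and Topology Monographs {\bf 7} (2004), 1--26.

\bibitem{Wise}
D.T. Wise, \emph{Coherence, Local Indicability and Nonpositive Immersions}, Journal of the Institute of Mathematics of Jussieu {\bf 21} (2022), 659--674.

\end{thebibliography}
\end{document}
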